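\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\tn}[1]{\lVert #1\rVert_{\mathbb T}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\step}[2]{\par\medskip\noindent\textit{Step #1: #2.}\ }

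\title{Almost-sure invariant tori for cubic NLS\\ in a subquadratic trap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let
\[
 H=-\Delta+|x|^\alpha+W,\qquad 0<\alpha<2,
\]
act on $L^2(\R^d)$, $d\ge1$, where $W$ is a Gaussian random potential supported in a ball. The eigenvalues of $H$ grow sublinearly, even when $d=1$. We prove that, for almost every $W$ and every finite set of $b$ modes, the equation
\[
 iu_t=Hu+g|u|^2u,\qquad g\ne0,
\]
has small, spatially localized, quasi-periodic solutions with $b$ frequencies. Their actions fill a subset of $[\eps,2\eps]^b$ of asymptotically full measure. The main ingredient is a separation property for singular sites which needs no spectral gaps. It follows from a weighted resolvent estimate and from the arithmetic of the Bohr--Sommerfeld phase, a multiple of $E^{1/2+1/\alpha}$.
\end{abstract}

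\tableofcontents

\section{Introduction}
This paper concerns the Gross--Pitaevskii equation
\begin{equation}\label{eq:NLS}
 iu_t=Hu+g|u|^2u,\qquad H=H_0+W,\qquad H_0=-\Delta+|x|^\alpha,\qquad x\in\R^d,
\end{equation}
with $d\ge1$, $0<\alpha<2$ and $g\in\R\setminus\{0\}$. We fix an open ball $\mathbb B\subset\R^d$, and denote by $X$ the Banach space of real continuous functions on $\R^d$ which vanish outside $\mathbb B$. The potential $W$ is drawn from a centered Gaussian measure $\PP$ on $X$ with full support. Examples are the Brownian bridge when $d=1$, and random series with smooth and arbitrarily small terms in any dimension. No symmetry is imposed on $W$.

The operator $H$ describes a particle in a trap weaker than the harmonic one, with an impurity near the center. For $d=\alpha=1$ the trap is the symmetric version of the quantum bouncer. The spectrum is discrete, and Weyl's law reads
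\[
 \lambda_n\asymp n^{1/(d\gamma)},\qquad \gamma=\frac12+\frac1\alpha>1.
\]
The classical period increases with the energy, so the levels become denser and denser. We ask whether the quasi-periodic motions of finitely many modes survive the nonlinearity.

KAM theory for PDEs was founded by Kuksin and Wayne \cite{Kuksin,Wayne}, and Kuksin and P\"oschel \cite{KP} showed how to use the amplitudes as parameters. These theorems ask for normal frequencies which grow at least linearly. For a trap on the line this means $\alpha\ge2$. Bambusi and Graffi \cite{BG} proved reducibility of the quasi-periodically forced linear equation for $\alpha>2$. For $\alpha=2$, Kuksin \cite{Kuksin} treated smoothing nonlinearities, and Gr\'ebert and Thomann \cite{GT} treated local ones, after adding a typical potential to $x^2$. For the harmonic oscillator on $\R^d$, Gr\'ebert and Paturel \cite{GP} proved reducibility, and Liu, Qi and Shi \cite{LQS} constructed invariant tori of the nonlinear equation with a Hermite multiplier as parameter. The papers \cite{GT,LQS} are the closest to ours. Both use that distinct eigenvalues of $-\Delta+|x|^2$ are at distance at least $2$.

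Less is known when the gaps shrink. For linear time-periodic problems there are results on the Floquet spectrum and on the growth of energy, by Howland \cite{Howland}, Barbaroux and Joye \cite{BJ}, and Duclos, Lev and \v S\v tov\'\i\v cek \cite{DLS}. Invariant tori have been constructed for equations with sublinear dispersion on the circle \cite{BBHM,Xu}, where a smooth perturbation mainly couples Fourier modes with nearby indices. In a subquadratic trap, a localized perturbation couples a level to more and more of its neighbors as the energy grows. We know of no earlier construction of invariant tori of arbitrary dimension for \eqref{eq:NLS} with $\alpha<2$, in any space dimension.

The method of Craig, Wayne and Bourgain \cite{CW,B98,B05} dispenses with reducibility. What it needs is that the nearly resonant sites of the space--time lattice form separated clusters. On tori \cite{B98,BB} and on compact homogeneous spaces \cite{BCP} this is deduced from the fact that the eigenvalues are values of a quadratic polynomial at lattice points. We follow this method, and prove the separation in a different way.

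Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $H$, with real orthonormal eigenfunctions $\phi_n$. For $J=\{j_1,\dots,j_b\}\subset\N$ put
\[
 \lambda_J=(\lambda_{j_1},\dots,\lambda_{j_b}),\qquad
 (A_J)_{ik}=g(2-\delta_{ik})\int\phi_{j_i}^2\phi_{j_k}^2\dd x .
\]

\begin{theorem}[Almost-sure invariant tori]\label{thm:main}
Let $d\ge1$, $0<\alpha<2$ and $g\ne0$. There are $c=c(\alpha)>0$ and a set $X_*\subset X$ with $\PP(X_*)=1$ with the following property.

Let $W\in X_*$, let $J\subset\N$ have $b\ge1$ elements, and let $m>d$. Then $A_J$ is invertible, and for all small $\eps>0$ there is a compact set $\mathcal C_\eps\subset[\eps,2\eps]^b$ with
\[
 \lim_{\eps\to0}\eps^{-b}|\mathcal C_\eps|=1 .
\]
For each $\xi\in\mathcal C_\eps$, the vector $\omega=\lambda_J+A_J\xi$ is Diophantine, and \eqref{eq:NLS} has a solution $u\in C^\infty(\R;\operatorname{Dom}H)$ of the form
\[
 u(t,x)=\sum_{k=1}^b\sqrt{\xi_k}\,e^{-i\omega_kt}\phi_{j_k}(x)
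 +\sum_{\ell\in\Z^b}z_\ell(x)e^{-i\ell\cdot\omega t},
 \qquad
 \sum_\ell e^{|\ell|^c}\norm{\jp x^mz_\ell}_{L^\infty}\le C\eps^{3/2},
\]
where $C$ does not depend on $\eps$ or $\xi$.
\end{theorem}

\begin{remark}[Role of the potential]
The potential is fixed before $J$ and $\eps$ are chosen, and the actions are the only parameters. Randomness serves only to verify conditions (N1)--(N3) below. The closure of each orbit is an embedded invariant $b$-torus. Linear stability is not asserted.
\end{remark}

Two observations replace the gap condition. The first is that the linearized equation has localized coefficients, so that only the weighted resolvent of $H$ matters. A fast particle crosses the center in time $E^{-1/2}$, and a subquadratic trap sends it back with a phase that hardly depends on its impact parameter. Consequently, up to a negligible set, the weighted resolvent is large only at energies where a fixed multiple $f(E)$ of $E^\gamma$ is close to an integer. This holds in every dimension.

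The second observation is arithmetic. A chain of singular sites is a lattice path along which $f(\theta+\omega\cdot\ell)$ stays close to integers. We look for integer relations among these values, in the spirit of the determinant method of Bombieri and Pila \cite{BP}. For $\gamma>3/2$, a piece of the path either follows a line or produces two independent relations in each degree. The second alternative is rare for almost every $\omega$, and the first cannot last long. For $\gamma\le3/2$ the path is confined to a plane, and its length can be bounded directly.

Section~\ref{sec:prelim} proves the resolvent estimate. Section~\ref{sec:generic} establishes almost-sure nondegeneracy, using the zero-set argument of Dong, Jian and Yuan \cite{DJY}. Section~\ref{sec:sep} contains the separation theorem. Section~\ref{sec:linear} is the multiscale analysis. Its tools, namely the shift parameter, Cartan's estimate and algebraic elimination, come from \cite{BGS,B05}; we give the details because our operators have infinite-dimensional entries. Section~\ref{sec:newton} carries out the Newton iteration, and Section~\ref{sec:discussion} lists what remains open.

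\section{Preliminaries}\label{sec:prelim}
Throughout the paper,
\[
 \delta=\min(\gamma-1,\tfrac14),\qquad c=\delta/4 .
\]
We write $\norm\cdot$ for Hilbert space and operator norms, and $\tn t=\dist(t,\Z)$. On $\Z^b$ and $\R^b$ we use the maximum norm, and $\Lambda_R=\{\ell\in\Z^b:|\ell|\le R\}$.

\subsection{The operator and its function spaces}
By Neumann bracketing, $H$ has at most $C\jp E^{d\gamma}$ eigenvalues below $E$. For $m>d$ put $w=\jp x^{-m}$, and let $Y$ be the space with norm $\norm{h/w}_{L^\infty}$. It is a Banach algebra contained in $L^2$.

\begin{lemma}[Smoothing and confinement]\label{lem:smooth}
There are $\mu_0>0$ and Banach spaces $L^2=Y_0\supset\dots\supset Y_{i_0}=Y$, on which multiplication by $L^\infty$ functions is bounded, such that $\mathcal R=(H+\mu_0)^{-1}$ maps $Y_i$ boundedly to $Y_{i+1}$ for $i<i_0$. Moreover,
\begin{equation}\label{eq:confine}
 \norm h\le C\jp E^C\bigl(\norm{wh}+\norm{(H-E)h}\bigr),\qquad E\in\R .
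\end{equation}
\end{lemma}

\begin{proof}
For large $\mu_0$ the kernel of $\mathcal R$ is positive and dominated by that of $(1-\Delta)^{-1}$. So finitely many applications of $\mathcal R$ lead from $L^2$ to $L^2\cap L^\infty$, through spaces $L^2\cap L^p$. Also $(H+\mu_0)\jp x^{-s}\ge\jp x^{\alpha-s}$ for $0\le s\le m$. By the maximum principle $\mathcal R\jp x^{\alpha-s}\le\jp x^{-s}$, and finitely many further applications lead to $Y$.

With $\rho^\alpha=|E|+\norm W_{L^\infty}+1$ we have $\langle(H-E)h,h\rangle\ge\norm h^2-\rho^\alpha\norm{\mathbf 1_{|x|\le\rho}h}^2$. This gives \eqref{eq:confine}.
\end{proof}

In particular all eigenfunctions belong to $Y$.

\subsection{High-energy resolvent estimates}
Define
\[
 f(E)=\frac4\pi\int_0^\infty\sqrt{(E-r^\alpha)_+}\dd r=f(1)E^\gamma,\qquad
 \eta(E)=\max(E^{-1/2},E^{1-\gamma}).
\]
Given $b$, put $\tau_1=2d\gamma+b+1$. For $0<\kappa<\delta/10$, the set of \emph{singular energies} is $\Sigma=\Sigma'\cup\Sigma''$, where
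\[
 \Sigma'=\{E\ge1:\tn{f(E)}\le E^{4\kappa}\eta(E)\},\qquad
 \Sigma''=\{E\ge1:\dist(E,\spec H_0)\le E^{-\tau_1}\}.
\]
It does not depend on $W$.

\begin{proposition}[Weighted resolvent bound]\label{prop:res}
Let $m\ge(\tau_1+1)/\kappa$. For all large $E\notin\Sigma$,
\[
 \norm{w(H-E)^{-1}w}\le1,\qquad\norm{(H-E)^{-1}}\le CE^{2\tau_1}.
\]
\end{proposition}

\begin{proof}
Put $R=E^\kappa$, $k=\sqrt E$ and $\chi=\mathbf 1_{|x|\le R}$. We show that $\norm{\chi(H_0-E)^{-1}\chi}\to0$ as $E\to\infty$ outside $\Sigma$. Since $(1-\chi)w\le E^{-\tau_1-1}$, it follows that $\norm{w(H_0-E)^{-1}w}\to0$. Since $W/w^2$ is bounded, both claims then follow from the resolvent series.

Spherical harmonics, or parity if $d=1$, decompose $H_0$ into the operators
\[
 h_\nu=-\partial_r^2+U+r^\alpha,\qquad U=(\nu^2-\tfrac14)r^{-2},\qquad 2\nu\in\Z,\quad\nu\ge-\tfrac12,
\]
on $L^2(0,\infty)$. The boundary condition selects the behavior $r^{\nu+1/2}$ at $0$.

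\step1{large angular momentum}
Let $\nu\ge3kR$, so that $U-E\ge E$ on $(0,2R]$. Let $v=(h_\nu-E)^{-1}\chi F$ with $\norm F=1$. Let $\zeta_i$ equal $1$ on $[0,R+i]$ and decrease linearly to $0$ at $R+i+1\le2R$. Testing the equation against $\zeta_i^2v$ gives $E\norm{\zeta_iv}^2\le\norm{\zeta_iv}+\norm{\zeta_i'v}^2$, hence
\[
 \norm{\zeta_iv}\le E^{-1}+E^{-1/2}\norm{\zeta_{i+1}v}.
\]
As $\norm v\le E^{\tau_1}$, a bounded number of iterations gives $\norm{\chi v}\le C/E$.

\step2{the phase for small angular momentum}
Let $\nu<3kR$. Put $r_0=7R$ and $r_1=(E/2)^{1/\alpha}$. For $r\ge r_0$ we have $|U|\le9ER^2r^{-2}\le E/4$. Consider
\[
 \tilde h_\nu=-\partial_r^2+U+r^\alpha\mathbf 1_{r>r_0},\qquad
 j=\sqrt{\pi kr/2}\,J_\nu(kr),\qquad y=\sqrt{\pi kr/2}\,Y_\nu(kr).
\]
On $(0,r_0]$, the solution $\psi$ of $\tilde h_\nu\psi=E\psi$ which decays at infinity is a multiple of $j\cos\Phi+y\sin\Phi$. We compute $\Phi$ modulo $\pi$.

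We use the Liouville--Green approximation \cite[Ch.~6]{Olver}. Suppose that $q>0$ on an interval and that
\[
 \mathcal V=\int\bigl(|q''|q^{-3/2}+q'^2q^{-5/2}\bigr)+\sup|q'|q^{-3/2}
\]
is small. Then each real solution of $\psi''+q\psi=0$ satisfies $(q^{1/4}\psi,q^{-1/4}\psi')=a(\cos\vartheta,-\sin\vartheta)+O(a\mathcal V)$, with a constant $a\ge0$ and a phase $\vartheta$ such that $\vartheta'=\sqrt q$. Direct integration gives $\mathcal V=O(1/k)$, both for $q=E-U$ on $[r_0,\infty)$ and for $q=E-U-r^\alpha$ on $[r_0,r_1]$.

By the asymptotics of Bessel functions at infinity, $j$ and $y$ have the same amplitude, and their phases at $r_0$ are $\Phi_0$ and $\Phi_0-\pi/2$, where
\[
 \Phi_0=kr_0-\int_{r_0}^\infty(\sqrt{E-U}-k)\dd r-\frac{\nu\pi}2-\frac\pi4 .
\]
For $r\ge r_1$, the substitution $r=E^{1/\alpha}t$ gives $-E^{-2\gamma}\psi''+(t^\alpha+st^{-2}-1)\psi=0$ with $s=O(R^2E^{-2/\alpha})$. This equation has one simple turning point. The Airy approximation \cite[Ch.~11]{Olver}, whose error bound is uniform for small $s$, shows that the phase of $\psi$ at $r_1$ is $\pi/4-\int_{r_1}^\infty\sqrt{(E-U-r^\alpha)_+}\dd r+O(E^{-\gamma})$. We transport this phase to $r_0$, where the relative jump of $q$ is $O(R^2/E)$, and subtract it from $\Phi_0$. We get
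\[
 \Phi=kr_0+\int_{r_0}^\infty\Bigl(\sqrt{(E-U-r^\alpha)_+}-\sqrt{E-U}+k\Bigr)\dd r-\frac{(\nu+1)\pi}2+O(1/k).
\]

Compare the first two terms with $\frac\pi4f(E)$. On $[0,r_0]$ the error is $O(R^3/k)$. On $[r_0,r_1]$ the integrands differ by $O(|U|r^\alpha k^{-3})$, whose integral is $O(R^2\eta\log E)$. On $[r_1,\infty)$ we have $\int|U|/k\le CR^2k/r_1$. There the effect of $U$ on the first square root is at most that of changing $E$ by $\sup_{r\ge r_1}|U|$, which also changes the integral by $O(R^2k/r_1)$. Since $k/r_1\le CE^{1-\gamma}$,
\[
 \Phi=\frac\pi4\bigl(f(E)-2\nu-2\bigr)+O(R^3\eta).
\]
For $E\notin\Sigma'$ we conclude that $|\sin\Phi|\ge R^4/(4k)$.

\step3{the Green function}
On $(0,r_0]^2$ the kernel of $(\tilde h_\nu-E)^{-1}$ is
\[
 -k^{-1}j(r_<)\,(y+j\cot\Phi)(r_>).
\]
The kernel of the free outgoing resolvent in the same channel is $k^{-1}j(r_<)(ij-y)(r_>)$. Agmon's estimate \cite{Agmon} states that $(-\Delta-\lambda-i0)^{-1}$, cut off on both sides to the unit ball, has norm $O(\lambda^{-1/2})$ for $\lambda\ge1$. By scaling, the real and imaginary parts of the free kernel have norm $O(R/k)$ on $L^2(0,r_0)$, uniformly in $\nu$. So $(\tilde h_\nu-E)^{-1}$, cut off to $(0,r_0]$, has norm $O(R^{-3})$. The difference $h_\nu-\tilde h_\nu$ is supported in $(0,r_0]$ and is $O(R^2)$. The resolvent series therefore gives $\norm{\chi(h_\nu-E)^{-1}\chi}=O(R^{-3})$.
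\end{proof}

\section{Almost-sure nondegeneracy}\label{sec:generic}
We use two facts from \cite{Bogachev}. The Cameron--Martin space of $\PP$ is dense in $X$. If $h_1,\dots,h_n$ are orthonormal in that space, then $W=W'+\sum t_ih_i$, where $t$ is a standard Gaussian vector independent of $W'$. The next lemma is \cite[Theorem~3.1]{DJY}, adapted to general Gaussian measures and to open sets.

\begin{lemma}[Zero sets]\label{lem:zero}
Let $O\subset X$ be open and connected, and let $F:O\to\R$ be real analytic and not identically zero. Then $\PP(F=0)=0$.
\end{lemma}

\begin{proof}
Take nonzero Cameron--Martin vectors $h_1,h_2,\dots$ which are dense in $X$. The zeros of $F$ which are isolated zeros along the direction $h_i$ form a Borel set. It meets each line of that direction in a countable set, so it is null. At any other zero, all Taylor polynomials of $F$ vanish on all $h_i$, hence identically. This would force $F\equiv0$.
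\end{proof}

Let $O_n$ be the open set of $W$ for which $\lambda_1,\dots,\lambda_n$ are simple. We need its connectedness, which comes from the codimension-two rule of von Neumann and Wigner; compare \cite{Teytel}.

\begin{lemma}[Simple eigenvalues]\label{lem:conn}
The set $O_n$ is connected and has probability one.
\end{lemma}

\begin{proof}
Suppose that $\lambda$ has multiplicity $k\ge2$ at $W_0$, with real orthonormal eigenfunctions $\psi_1,\dots,\psi_k$. Near $W_0$, the eigenvalues close to $\lambda$ are those of an analytic real symmetric $k\times k$ matrix $M(W)$, with $DM(W_0)V=(\int V\psi_i\psi_j)_{ij}$; see \cite{Kato}. A nontrivial real combination of $\psi_1^2-\psi_2^2$ and $\psi_1\psi_2$ is a product of two eigenfunctions. By unique continuation it does not vanish identically on $\mathbb B$. So the equations $M_{11}-M_{22}=M_{12}=0$ define a submanifold of codimension two near $W_0$. It contains the nearby potentials for which the multiplicity is still $k$.

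By separability, the potentials with a multiple eigenvalue are covered by countably many such submanifolds $Z_i$. Each is null by Lemma~\ref{lem:zero}. Let $W_0,W_1\notin\bigcup Z_i$. The maps $(z,t)\mapsto W_j+t(z-W_j)$ from $Z_i\times(0,\infty)$ to $X$ are smooth Fredholm maps of index $-1$, so their images are meager \cite{Smale}. A point outside these images is joined to $W_0$ and $W_1$ by segments avoiding $\bigcup Z_i$. Thus $O_n$ contains a dense connected set.
\end{proof}

Let $e_1,\dots,e_b$ be the standard basis of $\Z^b$.

\begin{theorem}[Twist and nonresonance]\label{thm:generic}
For every finite $J$ the law of $\lambda_J$ is absolutely continuous, and almost surely the following hold.
\begin{enumerate}[label=\textup{(N\arabic*)}]
\item All eigenvalues are simple, and $\det A_J\ne0$.
\item There are $c_*,\tau,p_*>0$ such that
\begin{align*}
 |\lambda_J\cdot\ell-\lambda_n|&\ge c_*\jp\ell^{-\tau}
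 &&\text{unless $(\ell,n)=(e_i,j_i)$ for some $i$},\\
 |\lambda_J\cdot p\pm\lambda_n\pm\lambda_{n'}|&\ge c_*(|p|+n+n')^{-\tau}
 &&\text{for $p\in\Z^b$, $|p|\ge p_*$, and all signs}.
\end{align*}
\end{enumerate}
\end{theorem}

\begin{proof}
\step1{a reference potential}
Let $J\subset\{1,\dots,n\}$. On $O_n$ the first $n$ eigenpairs are locally analytic. By Lemma~\ref{lem:smooth} and the eigenvalue equation, this holds with $\phi_i$ taking values in $Y$. So $\det A_J$ and the Gram determinant $\det(\int_{\mathbb B}\phi_i^2\phi_j^2)_{i,j\le n}$ are analytic on $O_n$. We find a point where neither vanishes; continuation from one example is used for similar purposes in \cite{PS,DJY}.

Choose $0\ge V\in C_c^\infty$ such that $-\Delta+V$ has a negative eigenvalue. For distinct $s_1,\dots,s_n$ close to $1$, the ground state energies of $-\Delta+s_iV$ are distinct and lie below the rest of all $n$ spectra. Take distinct $x_i\in\mathbb B$ and $W_t=t^2\sum s_iV(t(x-x_i))$. After dilation by $t$ and division by $t^2$, the wells move apart as $t\to\infty$. The trap term is nonnegative and tends to zero near each well. By IMS localization and min--max, $W_t\in O_n$ for large $t$, and the first $n$ rescaled eigenfunctions approach the translated ground states in $L^2$. They are uniformly bounded, by domination of the heat kernel, so the convergence also holds in $L^4$. Hence both matrices, divided by $t^d$, tend to invertible diagonal matrices.

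By Lemmas~\ref{lem:zero} and \ref{lem:conn}, both determinants are almost surely nonzero. This proves (N1). Since $D\lambda_i(W)V=\int V\phi_i^2$, the map $W\mapsto(\lambda_1,\dots,\lambda_n)$ is a submersion at almost every point. By Lemma~\ref{lem:zero} again, the eigenvalues are almost surely rationally independent.

\step2{the frequencies as coordinates}
Near a point where $\lambda_J$ is a submersion, choose orthonormal Cameron--Martin vectors $h_1,\dots,h_b$ on whose span $D\lambda_J$ is invertible. For $W=W'+\sum t_ih_i$ in a small ball, the map $t\mapsto\omega=\lambda_J(W)$ is bi-Lipschitz, uniformly in $W'$. Countably many such balls cover almost all of $X$. This proves absolute continuity.

Each $\lambda_n$ is $1$-Lipschitz in $W$. For fixed $W'$ it is therefore Lipschitz in $\omega$, with a constant independent of $n$. Let $\varsigma,\varsigma'\in\{0,\pm1\}$. If $|p|\ge p_*$ with $p_*$ large, the function $\omega\cdot p+\varsigma\lambda_n+\varsigma'\lambda_{n'}$ expands distances in the direction of the largest coordinate of $p$. So its modulus is less than $s$ only on a set of measure $O(s)$. By the Borel--Cantelli lemma and rational independence, almost surely its modulus is at least $c_*(|p|+n+n')^{-b-3}$. This gives the second bound in (N2).

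For the first bound only $n\le C\jp\ell^{d\gamma}$ matter. The case $|\ell|\ge p_*$ has just been treated, and the finitely many remaining divisors are nonzero.
\end{proof}

\section{Separation of singular sites}\label{sec:sep}
Let $\mathcal G(E_0)$ be the set of $\omega\in\R^b$ with the following property. If $\theta\ge E_0$ and $0=\ell_0,\ell_1,\dots,\ell_n\in\Z^b$ satisfy
\begin{equation}\label{eq:chain}
 |\ell_i-\ell_{i-1}|\le\theta^\kappa,\qquad\theta+\omega\cdot\ell_i\in\Sigma\qquad(1\le i\le n),
\end{equation}
then $|\ell_n|\le\frac12\theta^{1-\delta}$.

\begin{theorem}[Separation]\label{thm:sep}
If $\kappa$ is small enough in terms of $b$ and $\gamma$, almost every $\omega\in\R^b$ belongs to $\mathcal G(E_0)$ for some $E_0\in\N$.
\end{theorem}

\subsection{Relations on finite sets}
For a finite set $A\subset\Z^b$ and $i\ge1$, a \emph{relation of order $i$} is a vector $(n_a)\in\mathbb Q^A$ such that $\sum n_aP(a)=0$ for all polynomials $P$ of degree less than $i$. Its \emph{leading form} is
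\[
 Q(\omega)=\sum_{a\in A}n_a(\omega\cdot a)^i .
\]
This form vanishes exactly when the relation also has order $i+1$. Let $V_i(A)$ be the space of leading forms. The next lemma is an elementary case of known results on Hilbert functions of finite sets \cite{BGM}.

\begin{lemma}[Few relations force a line]\label{lem:line}
Let $k\ge1$, $D=\binom{b+k}k$ and $\#A>D$. Then $V_i(A)\ne0$ for $1\le i\le k+1$. If $\dim V_i(A)=1$ for some $i\le k$, then all but at most $kD$ points of $A$ lie on one line.
\end{lemma}

\begin{proof}
Let $\mathcal F_i$ be the space of restrictions to $A$ of polynomials of degree at most $i$. If $V_i=0$, then $\mathcal F_i=\mathcal F_{i-1}$. This space is then stable under multiplication by linear functions, so it contains all functions on $A$. For $i\le k+1$ this contradicts $\#A>D$.

Suppose that $\dim V_i=1$, and let $0\ne Q\in V_{i+1}$ come from $(n_a)$. The derivative $\partial_vQ$ is the leading form of the relation $((i+1)n_a\,v\cdot a)$ of order $i$. So $v\mapsto\partial_vQ$ has rank one. Hence $Q$ is a multiple of $(\omega\cdot p)^{i+1}$ for some $p$, and $(\omega\cdot p)^i$ spans $V_i$. In particular the direction of $p$ does not depend on $Q$.

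For $v\perp p$ it follows that multiplication by $v\cdot a$ preserves the relations of order $i+1$. By duality it preserves $\mathcal F_i$. So $\mathcal F_i$ contains all functions which are constant on lines parallel to $p$, and $A$ lies on at most $D$ such lines.

Suppose that two of these lines, $a+\R p$ and $a'+\R p$, each contain $i$ points of $A$. Subtracting the divided differences of order $i-1$ along the two lines gives a relation of order $i$. Its leading form is $i(\omega\cdot p)^{i-1}\,\omega\cdot(a-a')$ plus a multiple of $(\omega\cdot p)^i$. This is not in $V_i$, a contradiction. So all the lines but one contain fewer than $k$ points.
\end{proof}

\subsection{Proof of the separation theorem}
\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Restrict $\omega$ to a bounded cube. Let $E$ be a large power of $2$ and $K=2E^\kappa$. We treat all $\theta\in[E,2E]$ after discarding a set of $\omega$ of measure $O(1/K)$. The Borel--Cantelli lemma then gives the theorem.

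We write $x\la y$ for $x\le K^Cy$, where $C$ depends only on $b$ and $\gamma$. Only finitely many such exponents occur. We choose $\kappa$ last, so that each $K^C$ is smaller than every fixed positive power of $E$ with which it is compared.

\step1{reductions}
We may erase loops, and stop a sequence \eqref{eq:chain} when it first violates the asserted bound. Its points are then distinct, and the numbers $x_i=\theta+\omega\cdot\ell_i$ lie in $[E/2,4E]$. By the choice of $\tau_1$, outside a set of measure $O(1/E)$,
\[
 |\lambda-\lambda'-\omega\cdot p|>2(E/2)^{-\tau_1}
 \qquad\text{for }0<|p|\le E,\quad\lambda,\lambda'\in\spec H_0\cap[0,5E].
\]
So at most one $x_i$ lies in $\Sigma''$. Call a sequence of distinct points a \emph{chain} if its steps are at most $K$, $x_i\in[E/2,4E]$, and $\tn{f(x_i)}\la\eta(E)$. It suffices to show that chains have diameter $\la E^{1-2\delta}$. Note that $1-2\delta\ge\max(\frac12,3-2\gamma)$.

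A nonconstant integer polynomial $Q$ of degree $n$ satisfies $|\{|Q-t|\le s\}|\le Cs^{1/n}$ on our cube for every $t$, by the Remez inequality. Hence we may assume that
\begin{equation}\label{eq:dioph}
 |Q(\omega)|\ga1,\qquad\text{and}\qquad\tn{f(1)Q(\omega)}\ga1\quad\text{if $Q$ is nonconstant},
\end{equation}
for all nonzero integer polynomials of degree at most $2\gamma+1$ with coefficients $\la1$. The exponent in the bound on the coefficients is fixed beforehand, by Step~3.

\step2{the case $\gamma\le3/2$}
Put $P=E^{\gamma-1}=1/\eta(E)$. On $[E/2,4E]$ we have $f'\asymp P$ and $f''\asymp E^{\gamma-2}\le1/P$. Translate the chain so that $\ell_0=0$. Let $p_i=\ell_{i+1}-\ell_i$ and $y_i=f'(x_i)$, and let $z_i$ be the difference of the integers nearest to $f(x_{i+1})$ and $f(x_i)$. Taylor's formula gives
\[
 |y_i\,\omega\cdot p_i-z_i|\la1/P,\qquad|y_{i+1}-y_i|\la1/P .
\]
By \eqref{eq:dioph}, the numbers $y\in[y_0-1,y_0+1]$ with $\tn{y\,\omega\cdot p}\la1/P$ for some $0<|p|\le K$ are covered by $\la1$ intervals of length $\la1/P$. The $y_i$ move inside this set by steps $\la1/P$. Thus $|y_i-y_0|\la1/P$ for all $i$, and
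\begin{equation}\label{eq:caseI}
 |y_0\,\omega\cdot p_i-z_i|\la1/P,\qquad
 |\omega\cdot\ell_n|\la E^{3-2\gamma},\qquad
 \Bigl|y_0\,\omega\cdot\ell_n-\sum_{i<n}z_i\Bigr|\la E^{3-2\gamma}/P .
\end{equation}
The last bound is the mean value theorem for $f(x_n)-f(x_0)$.

For fixed $y\asymp P$ and three independent integer vectors $p$, the three conditions $\tn{y\,\omega\cdot p}\la1/P$ define a set of measure $\la P^{-3}$. Summing over the vectors in $\Lambda_K$ and over a $1/P$-net of values of $y$ gives measure $\la1/P$. We discard this set. Then the steps $p_i$ span a space of dimension at most two. If the dimension is one, \eqref{eq:dioph} and \eqref{eq:caseI} give $|\ell_n|\la E^{3-2\gamma}$.

Otherwise let $p,p'$ be independent steps. Every step is tied to $p,p'$ by an integer relation with coefficients $\la1$. By \eqref{eq:caseI}, the same combination of the $z_i$ is an integer of modulus less than one. Hence $z_i=z(p_i)$ for a linear form $z$ on the plane. On the basis $p,p'$, the two forms $\omega\cdot\ell$ and $y_0\,\omega\cdot\ell-z(\ell)$ have determinant
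\[
 \omega\cdot\bigl(z(p)p'-z(p')p\bigr),\qquad\text{where }0<|z(p)|,|z(p')|\le CKP .
\]
We have $|np'-n'p|\ge|(n,n')|/(2K)$, and the sum of $|(n,n')|^{-1}$ over $0<|(n,n')|\le CKP$ is $O(KP)$. So outside a set of measure $O(1/K)$, all these determinants have modulus $\ga1/P$. Cramer's rule and \eqref{eq:caseI} now give $|\ell_n|\la E^{3-2\gamma}$.

\step3{windows, for $\gamma>3/2$}
From now on $\eta(E)=E^{-1/2}$. Let $k\ge2$ be the integer with $k-\frac12<\gamma\le k+\frac12$. Put $n_0=2kD+k+3$, with $D$ as in Lemma~\ref{lem:line}. The $s$-th \emph{window} of a chain is $A_s=\{\ell_{s+t}-\ell_s:0\le t<n_0\}$. There are $\la1$ possible windows. By Cramer's rule, their relations are spanned by integer relations of size $\la1$, and we use only these.

For such a relation of order $i\le k$, with leading form $Q$, put
\begin{equation}\label{eq:G}
 G(x,\omega)=\sum_an_af(x+\omega\cdot a)=\frac{f^{(i)}(x)}{i!}Q(\omega)+\text{remainder}.
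\end{equation}
The remainder, its first two derivatives in $\omega$, and $\partial_xG$ are all $\la E^{\gamma-i-1}$ in modulus. For a relation on $A_s$ we have
\begin{equation}\label{eq:Gsmall}
 \tn{G(x_s,\omega)}\la E^{-1/2}.
\end{equation}

Suppose that $\gamma\le k$, and take $i=k$ and $Q\ne0$. If $\gamma<k$, the main term in \eqref{eq:G} has modulus $\ga E^{\gamma-k}$ and less than $1/2$. If $\gamma=k$, it equals $f(1)Q(\omega)$. In both cases \eqref{eq:dioph} contradicts \eqref{eq:Gsmall}. So chains have fewer than $n_0$ points. It remains to treat $k<\gamma\le k+\frac12$.

\step4{corners are rare}
Call a window $A$ a \emph{corner} if $\dim V_i(A)\ge2$ for all $i\le k$. For each $i$ choose two relations with independent leading forms $Q,Q'$, and let $G_i$ be the corresponding $\R^2$-valued function \eqref{eq:G}. Some $2\times2$ Jacobian minor of $(Q,Q')$ is a nonzero polynomial, because otherwise Euler's identity gives $Q\dd Q'=Q'\dd Q$.

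Fix $x$ and $A$. We claim that the set $Z$ of $\omega$ which satisfy \eqref{eq:dioph} and
\begin{equation}\label{eq:corner}
 \dist(G_i(x,\omega),\Z^2)\la E^{-1/2}\qquad(1\le i\le k)
\end{equation}
has measure $\la E^{-k}$. Use nested grids of cubes with sides $E^{i-\gamma}$, $0\le i\le k$. Consider a cube of level $i\ge1$ which meets $Z$. On it, the matrix $E^{i-\gamma}D_\omega G_i$ has entries $\la1$, a minor $\ga1$, and oscillation $\la E^{k-\gamma}$. So on the coordinate planes belonging to that minor,
\[
 |G_i(x,\omega)-G_i(x,\omega')|\ga E^{\gamma-i}|\omega-\omega'| .
\]
The oscillation of $G_i$ on the cube is $\la1$. Hence the $i$-th condition in \eqref{eq:corner} holds on a proportion $\la E^{-1}$ of the cube. On a cube of level $i-1$ the oscillation of $G_i$ is $\la E^{-1}$. So a proportion $\la E^{-1}$ of the subcubes meets $Z$. Multiplying over $i$ proves the claim.

Take an $E^{3/2-\gamma}$-net of $[E/2,4E]$ with $O(E^{\gamma-1/2})$ points. Mark a point of the net if it satisfies \eqref{eq:corner} for some corner. Since $|\partial_xG_i|\la E^{\gamma-2}$, the point nearest to $x_s$ is marked whenever $A_s$ is a corner. By the claim and Markov's inequality, outside a set of measure $O(1/K)$ the number of marked points is
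\begin{equation}\label{eq:marked}
 \la E^{\gamma-k-1/2}.
\end{equation}

\step5{straight pieces are short}
Consider a run of consecutive windows, none of which is a corner. By Lemma~\ref{lem:line}, all but $kD$ of the chain points in each of them lie on a line. The lines of consecutive windows share at least two points, so there is only one line. Let $p$ be its primitive direction, so that $|p|\le n_0K$.

In each window, a divided difference along the line gives an integer relation of order $k$ with leading form $q_s(\omega\cdot p)^k$, where $q_s$ is an integer and $1\le q_s\la1$. Put $y_s=f^{(k)}(x_s)(\omega\cdot p)^k/k!$. Since $\gamma-k-1\le-1/2$,
\[
 \tn{q_sy_s}\la E^{-1/2},\qquad|y_{s+1}-y_s|\la E^{-1/2}.
\]
Distinct rationals with denominators $\la1$ are $\ga1$ apart. So all $y_s$ are within $\la E^{-1/2}$ of the same rational. As $|f^{(k+1)}|\asymp E^{\gamma-k-1}$, we get $|x_s-x_{s'}|\la E^{k+1/2-\gamma}$. The points $\ell_s$ are within $n_0K$ of the line, and $|\omega\cdot p|\ga1$. Thus the run has diameter $\la E^{k+1/2-\gamma}\le E^{1/2}$.

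If $\gamma<k+\frac12$, there are no corners by \eqref{eq:marked}, and the proof is complete. If $\gamma=k+\frac12$, each run has $\la1$ points and there are $\la1$ marked points. A chain with more than $K^C$ points, for a suitable $C$, would contain two corners $A_s,A_{s'}$ with $0<|s-s'|\la1$ and the same marked point. Then $|\omega\cdot(\ell_s-\ell_{s'})|\le2E^{3/2-\gamma}\le2/E$, contrary to \eqref{eq:dioph}.
\end{proof}

Fix such a $\kappa$ for each $b$. By Theorems~\ref{thm:generic} and \ref{thm:sep} and the Lebesgue density theorem, almost surely, for every $J$,
\begin{enumerate}[label=\textup{(N3)}]
\item $\lambda_J$ is a density point of $\mathcal G(E_0)$ for some $E_0$.
\end{enumerate}

\section{The linearized operator}\label{sec:linear}
From now on $W$ and $J$ satisfy (N1)--(N3), and $\mathcal G=\mathcal G(E_0)$. We may assume that $m\ge(\tau_1+1)/\kappa$. Put $\Omega_\eps=\lambda_J+\eps A_J[1,2]^b$. Constants may depend on $W,J,m$, but never on $\eps$, which is small. Fix $C_0\ge4$ with $|\omega\cdot\ell|\le C_0|\ell|/4$ for $\omega\in\Omega_\eps$.

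\subsection{Regular sites}
Let $\mathcal T$ be the Banach space of sequences $T=(T_q)_{q\in\Z^b}$ of real $2\times2$ matrix functions of $x$ with
\[
 T_{-q}=T_q^{\mathsf T},\qquad|T|=\sum_qe^{|q|^c}\norm{w^{-2}T_q}_{L^\infty}<\infty .
\]
We assume $|T|\le C_T$, where the constant $C_T$ is chosen in Section~\ref{sec:newton}. Put $t_q=\eps\norm{w^{-2}T_q}_{L^\infty}$, so that $\sum t_qe^{|q|^c}\le\eps C_T\le\frac14$. On finitely supported sequences $h$ with values in $(\operatorname{Dom}H)^2$, define
\[
 (L(\theta)h)_\ell=\mathcal D(\theta+\omega\cdot\ell)h_\ell+\eps(T*h)_\ell,\qquad
 \mathcal D(\theta)=\diag(H-\theta,H+\theta).
\]
Write $[h]_\ell=\norm{wh_\ell}$ and
\[
 s_R(\theta)=\inf\{\norm{L(\theta)h}:\ \norm h=1,\ \operatorname{supp}h\subset\Lambda_R\}.
\]
Here $L(\theta)h$ is measured on all of $\Z^b$, so that no boundary states appear. The function $s_R$ is $1$-Lipschitz in $\theta$ and in $T$.

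For $Q\ge1$, we call $\theta$ \emph{$(R,Q)$-regular} if, for all $h$,
\[
 [h]_0\le Q\max_{|p|\le R}\norm{(L(\theta)h)_p}+\tfrac14\sup_p[h]_p .
\]
The \emph{energy} of a site $\ell$ for $L=L(\theta)$ is $\theta+\omega\cdot\ell$, and a site is regular if its energy is. At such a site, apply the definition to $h$ cut off to $\ell+\Lambda_{2R}$. This gives
\begin{equation}\label{eq:local}
 [h]_\ell\le Q\max_{|p|\le R}\Bigl(\norm{(Lh)_{\ell+p}}+\sum_{|q|>R}t_q[h]_{\ell+p-q}\Bigr)
 +\tfrac14\max_{|p|\le2R}[h]_{\ell+p}.
\end{equation}
Inverting $\mathcal D(\theta)$ gives two criteria, the first by Proposition~\ref{prop:res}.
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item If $|\theta|$ is large and $|\theta|\notin\Sigma$, then $\theta$ is $(0,|\theta|^C)$-regular.
\item If $\dist(\pm\theta,\spec H)\ge1/Q\ge4C_T\eps$ for both signs, then $\theta$ is $(0,Q)$-regular.
\end{enumerate}
By \eqref{eq:confine} there is $C_1$ such that, for large $N$, $|\theta|\le2C_0N$, and $h$ supported in $\Lambda_N$,
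\begin{equation}\label{eq:glue}
 [h]_\ell\le Q\norm{Lh}+\tfrac14\sup[h]\ \text{ for all }\ell\in\Lambda_N
 \quad\Longrightarrow\quad\norm h\le N^{C_1}Q\norm{Lh}.
\end{equation}

\begin{lemma}[Barriers]\label{lem:barrier}
Let $0\in\Gamma\subset\Lambda_R$ and $1\le(2n+1)K\le R$. Suppose that every site within distance $(2n+1)K$ of both $\Gamma$ and its complement is $(K,Q)$-regular for $L(\theta)$. If
\[
 CR^b\bigl(4^{-n}+Qe^{-K^c}\bigr)\le s\le\min(1,s_R(\theta)),
\]
with $C=C(b)$, then $\theta$ is $(3R,CR^bQ/s)$-regular.
\end{lemma}

\begin{proof}
Put $B=\sup[h]$ and $B'=\max_{|p|\le3R}\norm{(Lh)_p}$. Let $B_i$ be the maximum of $[h]$ over the sites within $(2i+1)K$ of both sets. By \eqref{eq:local}, $B_i\le QB'+Qe^{-K^c}B+B_{i+1}/4$ for $i<n$. Hence $B_0\le2QB'+(2Qe^{-K^c}+4^{-n})B$.

For each $q$, at most $2\#\Gamma$ pairs $(\ell,\ell-q)$ have exactly one member in $\Gamma$. So $\norm{[L,\mathbf 1_\Gamma]h}\le2\#\Gamma\,(B_0+e^{-K^c}B)$. Now use $s[h]_0\le s\norm{\mathbf 1_\Gamma h}\le\norm{\mathbf 1_\Gamma Lh}+\norm{[L,\mathbf 1_\Gamma]h}$.
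\end{proof}

\subsection{High energies}
We fix the exponents
\[
 \sigma=\frac{\kappa c}4,\qquad\beta=\frac\sigma{4(b+d\gamma+1)},\qquad\sigma'=\frac{\beta\sigma}2,\qquad a_0=\frac2{\sigma'} .
\]

\begin{lemma}[Regularity at high energy]\label{lem:high}
Let $\omega\in\mathcal G\cap\Omega_\eps$, let $|\theta|$ be large, and put $R=|\theta|^{1-\delta}$. If $e^{-|\theta|^\sigma}\le s\le\min(1,s_R(\theta))$, then $\theta$ is $(3R,|\theta|^C/s)$-regular.
\end{lemma}

\begin{proof}
Suppose $\theta>0$; otherwise replace $\ell$ by $-\ell$ in what follows. Let $\Gamma_0\ni0$ be the set of endpoints of sequences \eqref{eq:chain}, and let $\Gamma$ be its $\theta^\kappa/2$-neighborhood. Then $\Gamma\subset\Lambda_R$, because $\omega\in\mathcal G$. A site within $\theta^\kappa/5$ of both $\Gamma$ and its complement is not in $\Gamma_0$, but it is within $\theta^\kappa$ of $\Gamma_0$. So its energy is not in $\Sigma$, and (R1) applies. Use Lemma~\ref{lem:barrier} with $K=n=\lfloor\theta^{\kappa/3}\rfloor$.
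\end{proof}

The next lemma is an eigenvalue variation argument, as in \cite{B05,BB}.

\begin{lemma}[Monotonicity]\label{lem:mono}
For each large integer $R$ there are real functions $\mu_n(\omega,T,\theta)$, $n\ge1$, defined for $\omega\in\Omega_\eps$, $|T|\le C_T$ and $\theta\ge C_0R$, such that
\begin{align*}
 |\mu_n(\omega,T,\theta)-\mu_n(\omega,T,\theta')|&\ge\tfrac12|\theta-\theta'|,\\
 |\mu_n(\omega,T,\theta)-\mu_n(\omega',T',\theta)|&\le C\bigl(R|\omega-\omega'|+\eps|T-T'|\bigr).
\end{align*}
If $s_R(\theta)<s\le\frac14$, then $|\mu_n|\le4s$ for some $n\le|\theta|^C$. The same holds on $\theta\le-C_0R$.
\end{lemma}

\begin{proof}
Compress $L(\theta)$ to $\Lambda_R$, and split it into blocks $L_{\pm\pm}$ according to the two components. Then $L_{--}\ge\theta/2$. Let $\mu_n$ be the ordered eigenvalues of $S=L_{++}-L_{+-}L_{--}^{-1}L_{-+}$. We have $\partial_\theta S\le-\frac12$, and both inequalities follow from min--max and the resolvent identity. If $\norm h=1$ and $\norm{Lh}<s$, then $\norm{h^-}\le\frac12$ and $\norm{Sh^+}\le2s$. So some $|\mu_n|\le4s$. Finally $S\ge H-2\theta$, which bounds $n$.
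\end{proof}

\subsection{The inductive step}
For an integer $M$ put
\[
 R_M(\theta)=\max(M,|\theta|^{1-\delta}),\qquad
 \mathcal B_M=\{\theta:s_{R_M(\theta)}(\theta)<e^{-M^\sigma}\}.
\]
We say that $(\omega,T)$ has \emph{property $P(M)$} if
\begin{enumerate}[label=\textup{(\alph*)}]
\item the set $\{|\theta|\le C_0M:s_M(\theta)<e^{-M^\sigma/2}\}$ has measure at most $e^{-M^{\sigma'}}$;
\item every $\theta\notin\mathcal B_M$ is $(3R_M(\theta),\jp\theta^Ce^{2M^\sigma})$-regular, with $C$ from Lemma~\ref{lem:high}.
\end{enumerate}
For large $M$ we have $R_M(\theta)=M$ if $|\theta|\le C_0M$, and $C_0R_M(\theta)\le|\theta|$ otherwise. So (a) and Lemma~\ref{lem:mono} give
\begin{equation}\label{eq:measB}
 |\mathcal B_M\cap[-4C_0N,4C_0N]|\le N^Ce^{-M^{\sigma'}}\qquad(N\ge M).
\end{equation}

We use Cartan's estimate in the following form \cite[Lecture~11]{Levin}. Let $\varphi$ be holomorphic with $|\varphi|\le1$ on the unit disc, and let $|\varphi(z_1)|\ge e^{-\Lambda}$ for some $|z_1|\le\frac14$. Then, for $t\ge1$, we have $|\varphi|\ge e^{-C\Lambda t}$ on $[-\frac14,\frac14]$ outside a set of measure $e^{-t}$.

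\begin{lemma}[One scale]\label{lem:step}
Let $\omega\in\mathcal G\cap\Omega_\eps$, let $N$ be large, and put $\Theta=[-2C_0N,2C_0N]$. Suppose that measurable sets $\mathcal S_1,\mathcal S_2\subset\Theta$ and numbers $1\le Q_1,Q_2\le e^{N^{\sigma'}}$ satisfy:
\begin{enumerate}[label=\textup{(\roman*)}]
\item every $\theta\in\Theta\setminus\mathcal S_i$ is $(N^{1-\delta/2},Q_i)$-regular;
\item $|\mathcal S_2|\le N^{-C_1-b-1}/Q_1$;
\item if $\theta,\theta+\omega\cdot p\in\mathcal S_1$ and $|p|\le2N$, then $|p|\le N^\beta+|\theta|^{1-\delta/2}$.
\end{enumerate}
Then $P(N)$ holds.
\end{lemma}

\begin{proof}
Call a site of $\Lambda_N$ \emph{bad} if its energy is in $\mathcal S_1$.

\step1{proof of (b)}
For $|\theta|>C_0N$ use Lemma~\ref{lem:high}. Let $|\theta|\le C_0N$. By (iii), the bad sites form a set of diameter $O(N^{1-\delta/2})$. So for $r=N/3$ or $r=2N/3$, no bad site satisfies $\bigl||\ell|-r\bigr|\le N/10$. Apply Lemma~\ref{lem:barrier} with $\Gamma=\Lambda_r$, $R=N$, $K=N^{1-\delta/2}$, $n=\lfloor N^{\delta/4}\rfloor$ and $s=e^{-N^\sigma}$.

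\step2{no bad site of low energy}
Call $\theta\in[-C_0N,C_0N]$ \emph{low} if some bad site has energy of modulus less than $N^\beta$. By Lemma~\ref{lem:mono}, outside a set of $\theta$ of measure $N^Ce^{-N^{2\sigma'}}$, each site of $\Lambda_N$ whose energy $\theta'$ has modulus at least $N^\beta$ satisfies
\[
 s_{|\theta'|^{1-\delta}}(\theta')\ge e^{-N^{2\sigma'}}\ge e^{-|\theta'|^\sigma}.
\]
These sites are then regular by Lemma~\ref{lem:high}. If in addition $\theta$ is not low, \eqref{eq:glue} gives $s_N(\theta)\ge N^{-C}e^{-N^{2\sigma'}}>e^{-N^\sigma/2}$.

\step3{reduction to a small matrix}
Let $\theta_0$ be low, and put $\rho=N^{-C_1}/Q_1$. By (iii) there are $O(N^{b\beta})$ bad sites, and their energies have modulus at most $CN^\beta$. Let $L_0$ be $L(\theta_0)$ restricted to sequences supported in $\Lambda_N$. Suppose that, at the bad sites, both components of $h$ are orthogonal to the $\phi_n$ with $\lambda_n\le CN^\beta+1$. Then the hypothesis of \eqref{eq:glue} holds at these sites with $Q=1$, and at the others with $Q=Q_1$. So $\norm{L_0h}\ge\rho\norm h$ on a subspace of codimension at most $N^{\sigma/4}$.

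Define
\[
 Z=(L_0^*L_0+\rho^2)^{-1/2},\qquad B(z)=L(\theta_0+\rho z)Z,\qquad G(z)=B(\bar z)^*B(z).
\]
Then $G$ is a polynomial in $z$, $\norm{G(0)}\le1$, and $\norm{G(z)-G(0)}\le3|z|$ for $|z|\le1$. By min--max, $G(0)\ge\frac12$ on a spectral subspace of codimension $n\le N^{\sigma/4}$. For $|z|\le\frac1{12}$, the compression of $G(z)$ to this subspace has an inverse of norm at most $4$. The Schur complement $S(z)$ is a holomorphic $n\times n$ matrix with
\[
 \norm S\le20,\qquad\norm{S^{-1}}\le\norm{G^{-1}}\le C(1+\norm{S^{-1}}).
\]
For real $z$ in this disc, $\norm h^2=\norm{L_0Zh}^2+\rho^2\norm{Zh}^2\le2\norm{B(z)h}^2+3\norm{Zh}^2$. Together with $\norm Z\le1/\rho$, this gives
\begin{equation}\label{eq:Gs}
 \rho^2s_N^{-2}\le\norm{G(z)^{-1}}\le2+3s_N^{-2},\qquad s_N=s_N(\theta_0+\rho z).
\end{equation}

\step4{Cartan's estimate}
By (ii) there is a real $z_1$ with $|z_1|\le\frac1{48}$ such that, for $L(\theta_0+\rho z_1)$, no site of $\Lambda_N$ has its energy in $\mathcal S_2$. By \eqref{eq:glue} and \eqref{eq:Gs}, $|\det S(z_1)|\ge\exp(-CnN^{\sigma'})$. Apply Cartan's estimate to $20^{-n}\det S(z/12)$ with $t=2N^{\sigma'}$. Outside a proportion $2e^{-2N^{\sigma'}}$ of the interval $|\theta-\theta_0|\le\rho/48$, we obtain $\norm{S^{-1}}\le\exp(CN^{\sigma/4+2\sigma'})$. By \eqref{eq:Gs} this implies $s_N(\theta)\ge e^{-N^\sigma/2}$.

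Cover the low values of $\theta$ by such intervals with bounded overlap, and add the set from Step~2. The exceptional measure is at most $CNe^{-2N^{\sigma'}}+N^Ce^{-N^{2\sigma'}}$. This proves (a).
\end{proof}

Let $N_0$ be the largest power of $2$ below $\eps^{-c_0}$, where $c_0>0$ is a small constant.

\begin{lemma}[Initial scales]\label{lem:init}
If $c_0$ is small, there is $N_*$, independent of $\eps$, such that $P(N)$ holds for all $N_*\le N\le N_0$, $\omega\in\mathcal G\cap\Omega_\eps$ and $|T|\le C_T$.
\end{lemma}

\begin{proof}
Take $Q_i=N^{iC_2}$ with $C_2$ large. Let $\mathcal S_i$ consist of the points of $\Theta$ within $1/Q_i$ of $\pm\spec H$. Then (ii) holds, and (i) follows from (R2) if $c_0$ is small. In the situation of (iii), there are $n,n'\le CN^{d\gamma}$ with $|\lambda_J\cdot p\pm\lambda_n\pm\lambda_{n'}|\le2N^{-C_2}+C\eps N$. By (N2), $|p|<p_*\le N^\beta$.
\end{proof}

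\subsection{Exclusion of frequencies}
Put $M(N)=\lceil(\log N)^{a_0}\rceil$. For $N\ge N_0$ and $M=M(N)$, the number $e^{-M^{\sigma'}}\le e^{-(\log N)^2}$ is smaller than any fixed power of $\eps/N$.

\begin{lemma}[Removing double resonances]\label{lem:excl}
Let $N\ge N_0$ and $M=M(N)$. Let $\tilde T:\R^b\to\mathcal T$ be a polynomial of degree at most $D=\exp\sqrt{\log N}$. There is a set $\mathcal E_N(\tilde T)$ of measure at most $\eps^bN^{-\beta/4}$ with the following property. Suppose that $\omega\in\Omega_\eps\setminus\mathcal E_N(\tilde T)$, $|T|\le C_T-1$, $|T-\tilde T(\omega)|\le e^{-M}$, and that $(\omega,T)$ has $P(M)$. Then $\mathcal S=\mathcal B_M\cap[-4C_0N,4C_0N]$ satisfies:
\begin{enumerate}[label=\textup{(E\arabic*)}]
\item if $\theta,\theta+\omega\cdot p\in\mathcal S$ and $|p|\le4N$, then $|p|\le N^\beta+|\theta|^{1-\delta/2}$;
\item $\omega\cdot p\notin\mathcal S$ for $N\le|p|\le2N$.
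\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $L$ and $s_R$ are formed with $\tilde T(\omega)$. Put $\varrho=e^{-M^{\sigma'}}$. Let $\mathcal O$ be the set of $\omega\in\Omega_\eps$ such that $|\tilde T(\omega)|\le C_T$ and
\[
 |\{|\theta|\le C_0M:s_M(\theta)<\tfrac12e^{-M^\sigma/2}\}|\le\varrho .
\]
Put $\tilde{\mathcal S}(\omega)=\{|\theta|\le4C_0N:s_{R_M(\theta)}(\theta)<2e^{-M^\sigma}\}$. Under the hypotheses, $\omega\in\mathcal O$ and $\mathcal S\subset\tilde{\mathcal S}(\omega)$. So we define $\mathcal E_N(\tilde T)$ as the set of $\omega\in\mathcal O$ for which $\tilde{\mathcal S}(\omega)$ violates (E1) or (E2). It is a projection of a Borel set, hence measurable.

Split this set according to an index $i$ with $|p_i|=|p|$, and fix a line parallel to $e_i$, with coordinate $t$. By Fubini's theorem it suffices to bound the measure on the line by $2\eps N^{-\beta/3}$. We will remove a set of $t$ of measure at most $\eps N^{-\beta/3}$. We will cover the remaining pairs $(t,\theta)$ with $t\in\mathcal O$ and $\theta\in\tilde{\mathcal S}(t)$ by $N^C$ \emph{pieces}, such that any two points of a piece satisfy
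\begin{equation}\label{eq:piece}
 |\theta-\theta'|\le C\bigl(N^{2\beta/3}+|\theta|^{1-\delta}\bigr)|t-t'|+C\varrho .
\end{equation}

\step1{the covering suffices}
Fix $p$ and two pieces. Suppose that $(t,\theta)$ and $(t',\theta')$ both violate (E1) with this $p$ and these pieces. Applying \eqref{eq:piece} to both pieces and subtracting gives
\[
 |p||t-t'|\le C\bigl(N^{2\beta/3}+|\theta|^{1-\delta}+|p|^{1-\delta}\bigr)|t-t'|+C\varrho .
\]
Since $|p|>N^\beta+|\theta|^{1-\delta/2}$, it follows that $|t-t'|\le C\varrho$. For (E2), use one piece and $\theta=\omega\cdot p$, with the same conclusion. The total measure is at most $N^C\varrho\le\eps/N$.

\step2{pieces with $|\theta|>C_0M$}
On the line, $\tilde T$ takes values in a space of dimension at most $D+1$. Choose an Auerbach basis of this space, that is, a basis of unit vectors whose coordinate functionals have norm one. Let $\tau_j(t)$ be the coordinates of $\tilde T$. Remove the sets $\{|\tau_j|\le C_T,\ |\tau_j'|>N^{\beta/2}/\eps\}$. Each $\tau_j$ has at most $D$ intervals of monotonicity, so their total measure is $O(D^2\eps N^{-\beta/2})$. The rest of $\mathcal O$ lies in $O(D^2)$ intervals on which $\eps\tilde T$ is $(D+1)N^{\beta/2}$-Lipschitz.

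Fix such an interval, the sign of $\theta$, the integer $R=\lfloor R_M(\theta)\rfloor$, and $n\le N^C$. By Lemma~\ref{lem:mono}, the corresponding pairs with $|\mu_n|\le8e^{-M^\sigma}$ form a piece, and these pieces cover the range $|\theta|>C_0M$.

\step3{a finite matrix for $|\theta|\le C_0M$}
Let $\Pi$ project on the sites of $\Lambda_M$ and the modes with $\lambda_n\le2C_0M$. Let $\Pi'$ project on the same sites and the other modes. On the range of $\Pi'$ put $L'=\Pi'L\Pi'$ and $V=(L'-H)H^{-1}$. For $t\in\mathcal O$ we have $\norm V\le\frac23$ and $\norm{L'^{-1}}\le1$. Define
\[
 Z=-H^{-1}\sum_{j<M}(-V)^j\,\Pi'L\Pi,\qquad\Xi=L(1+Z)\Pi .
\]
Then $\norm Z\le\frac14$ and $\norm{L'Z+\Pi'L\Pi}\le(2/3)^M$. Let $\hat s(t,\theta)$ be the least singular value of $\Xi$ on the range of $\Pi$. Since $1+Z$ does not decrease norms on that range, $s_M\le\hat s$.

Conversely, let $h$ be a unit vector supported in $\Lambda_M$ with $\norm{Lh}\le2e^{-M^\sigma}$, and put $h'=h-(1+Z)\Pi h$. Then $h'=\Pi'h'$ and $\norm{L'h'}\le3e^{-M^\sigma}$. So $\norm{h'}\le3e^{-M^\sigma}$, $\norm{Lh'}\le6e^{-M^\sigma}$ and $\norm{\Pi h}\ge\frac12$. Hence $\hat s<s_0:=20e^{-M^\sigma}$ on $\tilde{\mathcal S}(t)\cap[-C_0M,C_0M]$.

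\step4{pieces with $|\theta|\le C_0M$}
The function $\Delta(t,\theta)=\det(\Xi^*\Xi-s_0^2)$ is a real polynomial of degree at most $(MD)^C$. For $t\in\mathcal O$ we have $\hat s>s_0$ outside a set of $\theta$ of measure $\varrho$. So $\Delta\not\equiv0$, unless the line misses $\mathcal O$. Moreover, each $\theta$ to be covered is within $2\varrho$ of some $\theta^*\in[-C_0M,C_0M]$ with $\hat s(t,\theta^*)=s_0$.

At this point $\Delta(t,\theta^*)=0$ and $s_M(\theta^*)\le\eps$. The second fact places $\theta^*$ within $C\eps M$ of some $\pm\lambda_n-\lambda_J\cdot\ell$ with $\ell\in\Lambda_M$. So $\theta^*$ lies in a set $I$ of measure at most $\eps M^C$ which does not depend on $t$.

By B\'ezout's theorem, apart from finitely many values of $t$, the curve $\Delta=0$ is a union of $(MD)^C$ graphs of $C^1$ functions $\theta(t)$ over intervals. We can arrange that on each graph either $|\dd\theta/\dd t|\le N^{\beta/2}$ throughout, or $|\dd\theta/\dd t|>N^{\beta/2}$ throughout. Remove the $t$ at which a graph of the second kind takes a value in $I$. This costs measure at most $(MD)^C\eps N^{-\beta/2}$. The vertical $2\varrho$-neighborhoods of the graphs of the first kind are the remaining pieces. Since $(MD)^C=N^{o(1)}$, the proof is complete.
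\end{proof}

Let $T_N$ be polynomials as in Lemma~\ref{lem:excl}, indexed by the powers of two $N\ge N_0$. For such a power $\bar N$, we call $(\omega,T)$ \emph{admissible up to $\bar N$} if $\omega\in\mathcal G\cap\Omega_\eps$, $|T|\le C_T-1$, and
\[
 \omega\notin\mathcal E_N(T_N),\qquad|T-T_N(\omega)|\le e^{-M(N)}\qquad(N_0\le N\le\bar N).
\]

\begin{proposition}[Regularity of distant sites]\label{prop:far}
If $(\omega,T)$ is admissible up to $\bar N$, each site with $N_0\le|\ell|\le\bar N$ is $\bigl(|\ell|^{1-\delta/2},\exp((\log|\ell|)^{a_0})\bigr)$-regular for $L(0)$.
\end{proposition}

\begin{proof}
Let $N\in[N_0,\bar N]$ be a power of two, and suppose that $P$ holds at all scales in $[N_*,N]$. For $N=N_0$ this is Lemma~\ref{lem:init}. Put $M_1=M(N)$ and $M_2=\lceil M_1^{1/\sigma'}\rceil$. Both lie in $[N_*,N]$. For $N<N'\le2N$ apply Lemma~\ref{lem:step} at scale $N'$, with $\mathcal S_i=\mathcal B_{M_i}\cap\Theta$ and $Q_i=e^{3M_i^\sigma}$. Hypothesis (i) follows from (b), hypothesis (ii) from \eqref{eq:measB}, and hypothesis (iii) from (E1). So $P$ holds up to $2N$, and the induction continues. The assertion for $N\le|\ell|\le2N$ follows from (E2) and part (b) of $P(M_1)$.
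\end{proof}

\section{Construction of the tori}\label{sec:newton}
Write $\omega=\lambda_J+\eps A_J\zeta$ with $\zeta\in[1,2]^b$. We look for $u=\sqrt\eps\sum v_\ell e^{-i\ell\cdot\omega t}$ with real functions $v_\ell$. With $\check v_\ell=v_{-\ell}$, equation \eqref{eq:NLS} becomes
\[
 F(v)_\ell:=(H-\omega\cdot\ell)v_\ell+\eps g\,(v*\check v*v)_\ell=0 .
\]
Let $v^0$ have the entries $\sqrt{\zeta_i}\,\phi_{j_i}$ at $e_i$, and no others. We call these $b$ directions \emph{tangential}, and their orthogonal complement \emph{normal}. Put
\[
 |v|_r=\sum_\ell e^{r|\ell|^c}\norm{v_\ell}_Y,\qquad
 \norm h_{\mathcal H_r}^2=\sum_\ell e^{2r|\ell|^c}\norm{h_\ell}^2 .
\]
For $r\ge0$ the first is an algebra norm. The derivative $F'(v)$ is symmetric. We have $L(0)(k,\check k)=(F'(v)k,(F'(v)k)^\vee)$ for
\[
 T=T(v)=g\begin{pmatrix}2v*\check v&v*v\\ \check v*\check v&2v*\check v\end{pmatrix}.
\]
We choose $C_T$ so that $|T(v)|\le C_T-1$ whenever $|v-v^0|_1\le1$.

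\subsection{The initial approximation and the linear estimate}

\begin{lemma}[Initial approximation]\label{lem:start}
If $c_0$ is small, there are polynomials $v^{(D)}(\omega)$ of degree at most $D$, $1\le D\le N_0$, with values supported in $\Lambda_{N_0}$, such that $v_0=v^{(N_0)}$ satisfies on $\Omega_\eps$
\[
 |v_0-v^0|_2\le C_3\eps,\qquad|F(v_0)|_2\le e^{-N_0/3},\qquad|v_0-v^{(D)}|_2\le C2^{-D}.
\]
\end{lemma}

\begin{proof}
Let $\zeta$ range over the complex polydisc $|\zeta_i-\frac32|\le1$. We solve $F(v)_\ell=0$ for $\ell\in\Lambda_{N_0}$, with $v$ supported in $\Lambda_{N_0}$, in the algebra norm $\sum e^{|\ell|}\norm{v_\ell}_Y$. By (N2), the normal divisors satisfy
\begin{equation}\label{eq:near}
 |\lambda_n-\omega\cdot\ell|\ge\tfrac12c_*\jp\ell^{-\tau}\ge\eps^{1/2}\qquad(\ell\in\Lambda_{N_0}).
\end{equation}
By Lemma~\ref{lem:smooth}, the inverse of $H-\omega\cdot\ell$ on the normal part of $Y$ has norm at most $C\jp\ell^{\tau+i_0}\le\eps^{-1/4}$.

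Fix bounded tangential coordinates $a\in\mathbb C^b$. The normal equation is a fixed point problem with Lipschitz constant $O(\eps^{3/4})$ on the unit ball. Its first iterate is supported in $\Lambda_3$ and is $O(\eps)$. So it has a holomorphic solution of size $O(\eps)$. The tangential equations, divided by $\eps$, become
\begin{equation}\label{eq:bif}
 a_i\sum_k(A_J)_{ik}(a_k^2-\zeta_k)=O(\eps).
\end{equation}
At $a_i=\sqrt{\zeta_i}$, the left side has the invertible derivative $2\diag(a)A_J\diag(a)$. The implicit function theorem gives a solution $v_*=v^0+O(\eps)$ which is holomorphic in $\zeta$ and real for real $\zeta$.

The sequence $F(v_*)$ is bounded in our norm and vanishes on $\Lambda_{N_0}$, so $|F(v_*)|_2\le e^{-N_0/2}$. Let $v^{(D)}$ be the Taylor polynomial of $v_*$ at the center of the polydisc. On $[1,2]^b$, Cauchy's estimate gives $|v_*-v^{(D)}|_2\le C2^{-D}$ and $|H(v_*-v^{(D)})|_2\le CN_02^{-D}$. The claims follow.
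\end{proof}

Put $Q_N=\exp((\log N)^{a_0+1})$.

\begin{proposition}[A priori estimate]\label{prop:apriori}
Let $1\le r\le2$ and $|v-v^0|_r\le2C_3\eps$. Let $(\omega,T(v))$ be admissible up to $N$. Then every real $k$ supported in $\Lambda_N$, with values in $\operatorname{Dom}H$, satisfies
\[
 \norm k_{\mathcal H_{-r}}\le Q_N\norm{F'(v)k}_{\mathcal H_{-r}} .
\]
\end{proposition}

\begin{proof}
Put $h=(k,\check k)$, $\psi_\ell=e^{-r|\ell|^c}$, $B=\sup\psi_\ell[h]_\ell$ and $B'=\sup\psi_\ell\norm{(L(0)h)_\ell}$. Note that $\sum t_qe^{r|q|^c}\le C\eps$.

\step1{distant sites}
Let $N_0\le|\ell|\le N$, and let $R=|\ell|^{1-\delta/2}$ and $Q$ be as in Proposition~\ref{prop:far}. Since $c<\delta/2$, we have $\psi_\ell\le\frac32\psi_{\ell+p}$ for $|p|\le2R$. By concavity, $(x+y)^c\le x^c+y^c-R^c/2$ for $x,y\ge R$. So \eqref{eq:local} gives
\[
 \psi_\ell[h]_\ell\le2QB'+\bigl(2Qe^{-R^c/2}+\tfrac38\bigr)B\le2QB'+\tfrac12B .
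\]

\step2{the other sites}
Let $y\in\R^b$ be the tangential coordinates of $k$, and $k^\perp$ its normal part. By \eqref{eq:near},
\[
 \psi_\ell\norm{k^\perp_\ell}\le\eps^{-1/2}B'+C\eps^{1/2}B\qquad(|\ell|\le N_0).
\]
We have $\eps T(v)=\eps T(v^0)+O(\eps^2)$ in the norm with weight $e^{r|q|^c}$, and $T(v^0)$ is supported in $\Lambda_2$. The tangential block of $F'(v^0)$ is $\eps$ times the derivative of the left side of \eqref{eq:bif}. So the tangential equations give
\[
 |y|\le C\eps^{-1}B'+C\max_{|\ell|\le3}\norm{k_\ell^\perp}+C\eps B\le C\eps^{-1}B'+C\eps^{1/2}B .
\]

The two steps yield $B\le C\bigl(\eps^{-1}+\exp((\log N)^{a_0})\bigr)B'$. We have $\eps^{-1}\le N^C$, and \eqref{eq:confine} gives $\norm k_{\mathcal H_{-r}}\le N^C(B+B')$. This proves the estimate.
\end{proof}

\subsection{The iteration and the proof of the main theorem}
Lemma~\ref{lem:excl} requires approximations which are polynomial in $\omega$. We therefore replace the inverse in Newton's method by a truncated Neumann series for the normal equations. Set
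\[
 N_n=4^nN_0,\qquad r_n=1+\frac1{n+1},\qquad\varrho_n=\exp(-N_n^{c/2}).
\]
Suppose that $v_n$ is a polynomial in $\omega$ with values supported in $\Lambda_{N_n}$. Write $N=N_{n+1}$, $r=r_n$ and $F=F(v_n)$, and let $\Pi$ be the restriction to $\Lambda_N$. Then $\Pi F=F$. Write $F'(v_n)=H+\mu_0-\mathcal K$, and put
\[
 \mathcal A=\Pi-\mathcal R\Pi\mathcal K:\mathcal H_r\to\Pi\mathcal H_r,\qquad I=\lceil N^9Q_N^2\rceil .
\]
With the adjoint taken in $\mathcal H_r$, define
\begin{gather*}
 h^{(0)}=-N^{-4}\mathcal A^*\sum_{i<I}(1-N^{-4}\mathcal A\mathcal A^*)^i\,\mathcal RF,\qquad
 h^{(i+1)}=\mathcal R\Pi(\mathcal Kh^{(i)}-F),\\
 v_{n+1}=v_n+h^{(i_0+1)}.
\end{gather*}
These formulas define polynomials on all of $\R^b$. By Lemma~\ref{lem:smooth}, the entries of $v_{n+1}$ and $Hv_{n+1}$ lie in $Y$. Each step multiplies the degree by at most $CI$, so
\begin{equation}\label{eq:degree}
 \deg v_n\le\exp\bigl((\log N_n)^{a_0+3}\bigr).
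\end{equation}

\begin{lemma}[Newton step]\label{lem:newton}
Suppose that $|v_n-v^0|_{r_n}\le2C_3\eps$, that $|F(v_n)|_{r_n}\le\varrho_n$, and that $(\omega,T(v_n))$ is admissible up to $N_{n+1}$. Then
\[
 |v_{n+1}-v_n|_{r_n}\le\varrho_n^{1/2},\qquad|F(v_{n+1})|_{r_{n+1}}\le\varrho_{n+1}.
\]
\end{lemma}

\begin{proof}
\step1{the series approximates a right inverse}
Let $y\in\Pi\mathcal H_r$. By Proposition~\ref{prop:apriori} and duality, there is $h\in\mathcal H_r$ with $\norm h_{\mathcal H_r}\le Q_N\norm y_{\mathcal H_r}$ and $\langle h,F'(v_n)k\rangle=\langle y,k\rangle$ for all $k$ supported in $\Lambda_N$. This means that $\mathcal Ah=\mathcal Ry$. Now $y=\mathcal Ay+\mathcal R\Pi\mathcal Ky$ and $\norm{\Pi\mathcal K}\le CN$. So $\mathcal A$ has a right inverse of norm at most $N^2Q_N$. Thus $(N^2Q_N)^{-2}\le\mathcal A\mathcal A^*\le N^4$, and
\[
 \norm{h^{(0)}}_{\mathcal H_r}\le I\varrho_n,\qquad
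 \norm{\mathcal Ah^{(0)}+\mathcal RF}_{\mathcal H_r}\le Ce^{-N}\varrho_n .
\]

\step2{the new error}
Put $r'=r_{n+1}$, $\chi=e^{-(r-r')N^c}$ and $h=h^{(i_0+1)}$. The difference
\[
 h^{(1)}-h^{(0)}=-(\mathcal Ah^{(0)}+\mathcal RF)-(1-\Pi)h^{(0)}
\]
has norm at most $CI\chi\varrho_n$ in $\mathcal H_{r'}$. Also $h-h^{(i_0)}=(\mathcal R\Pi\mathcal K)^{i_0}(h^{(1)}-h^{(0)})$. The operator $\Pi\mathcal K$ has norm $O(N)$ on the weighted spaces of sequences with values in any $Y_i$. So Lemma~\ref{lem:smooth} gives
\[
 |h|_r\le Q_N^C\varrho_n,\qquad|h-h^{(i_0)}|_{r'}\le Q_N^C\chi\varrho_n .
\]
By the definition of $h$,
\[
 F+F'(v_n)h=\Pi\mathcal K(h^{(i_0)}-h)-(1-\Pi)\mathcal Kh .
\]
The Taylor remainder of $F$ is $O(|h|_r^2)$. Hence $|F(v_{n+1})|_{r'}\le Q_N^C(\chi\varrho_n+\varrho_n^2)$. For small $\eps$ and all $n$, we have $\chi\le\varrho_n$ and $Q_N^C\le\varrho_n^{-1/4}$. Finally $\varrho_n^{7/4}\le\varrho_{n+1}$, because $2^c<7/4$.
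\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X_*$ be the set of potentials which satisfy (N1)--(N3) for every finite $J$. It has probability one. Fix $W\in X_*$, $J$ and $m$.

\step1{the set of frequencies}
Let $N\ge N_0$ be a power of two and $M=M(N)$. Let $n(N)$ be the least $n$ with $N_n^{c/2}\ge4M$. Put $v^{[N]}=v^{(2M)}$ if $n(N)=0$, and $v^{[N]}=v_{n(N)}$ otherwise. In the second case $N_{n(N)}\le CM^{2/c}$. By \eqref{eq:degree}, in both cases the polynomial $T_N=T(v^{[N]})$ has degree at most
\[
 \exp\bigl((C\log\log N)^{a_0+3}\bigr)\le\exp\sqrt{\log N}.
\]
Define
\[
 \Omega_\eps^*=(\mathcal G\cap\Omega_\eps)\setminus\bigcup_N\mathcal E_N(T_N).
\]
The set $\Omega_\eps$ lies in a ball of radius $C\eps$ about $\lambda_J$, and has measure $|\det A_J|\eps^b$. By (N3) and Lemma~\ref{lem:excl},
\[
 |\Omega_\eps\setminus\Omega_\eps^*|\le o(\eps^b)+C\eps^bN_0^{-\beta/4}=o(|\Omega_\eps|).
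\]

\step2{convergence}
Let $\omega\in\Omega_\eps^*$. We verify the hypotheses of Lemma~\ref{lem:newton} by induction on $n$. The two norm bounds follow from Lemma~\ref{lem:start} and the earlier steps, since $\sum\varrho_i^{1/2}\le C_3\eps$.

If $N_0\le N\le N_{n+1}$, then $4M(N)\le N_n^{c/2}$, so $n(N)\le n$. The earlier steps and Lemma~\ref{lem:start} give
\[
 |v_n-v^{[N]}|_1\le2\varrho_{n(N)}^{1/2}+C4^{-M(N)}\le C4^{-M(N)} .
\]
Hence $|T(v_n)-T_N(\omega)|\le e^{-M(N)}$. So $(\omega,T(v_n))$ is admissible up to $N_{n+1}$, and the induction continues.

It follows that $v_n$ converges to some $v$ with $|v-v^0|_1\le2C_3\eps$. Since $H$ is closed, $v_\ell\in\operatorname{Dom}H$ and $F(v)=0$.

\step3{the solution}
The equation $F(v)=0$ shows that $\norm{Hv_\ell}$ decays faster than any power of $|\ell|$. So $u=\sqrt\eps\sum v_\ell e^{-i\ell\cdot\omega t}$ belongs to $C^\infty(\R;\operatorname{Dom}H\cap Y)$ and solves \eqref{eq:NLS}. It has the stated form, with $\xi=\eps\zeta$ and $z=\sqrt\eps\,(v-v^0)$. Almost every vector is Diophantine. By inner regularity, $\Omega_\eps^*$ contains a compact set of Diophantine vectors whose relative measure in $\Omega_\eps$ tends to one. Let $\mathcal C_\eps$ be its preimage under $\xi\mapsto\lambda_J+A_J\xi$.
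\end{proof}

\section{Discussion}\label{sec:discussion}

\paragraph{Prescribed potentials.}
Sections~\ref{sec:linear} and \ref{sec:newton} apply to every $W$ and $J$ which satisfy (N1)--(N3). We have not verified these conditions for an explicit potential. In particular the theorem says nothing about $W=0$, where (N1) fails for $d\ge2$. Condition (N3) is qualitative, so the proof gives no rate for the relative measure of the excluded actions.

\paragraph{Stability.}
The proof bounds the size of resonant clusters and inverts the linearized operator. It does not reduce that operator to constant coefficients, and it leaves the linear stability of the tori open.

\paragraph{Other traps.}
The assumption $\alpha<2$ enters Proposition~\ref{prop:res} through the spread $E^{1-\gamma}$ of the phases in the channels that reach the center. For $\alpha>2$ and $d\ge2$ this bound on the spread is no longer small, and the argument does not apply. For a trap which is not radial at infinity, one would need a substitute for the single phase $f$. Besides Lemma~\ref{lem:smooth} and the bound on the counting function, the last two technical sections use the trap only through Proposition~\ref{prop:res} and conditions (N1)--(N3).

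\end{document}
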